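\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\av}[1]{\langle #1\rangle_t}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The optimal regularity of $p$-harmonic maps in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study vector-valued solutions of the $p$-Laplace system in dimension 2 near the zeros of their gradient. For every $1<p<\infty$, $p\neq2$, we show that their optimal order of H\"older regularity is
$\beta=\frac{p-2+\sqrt{p^2+12p-12}}{2(p-1)}$, endpoint included. This is strictly less than the order found by Iwaniec and Manfredi for scalar solutions. Critical points are isolated. At each of them the blow-up limit of order $\beta$ is, up to rotations, the map $r^\beta(\cos2\theta,\sin2\theta)$ times a well-defined coefficient. The proof uses monotonicity and blow-up, as do Chambolle and Lemenant at crack tips.
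\end{abstract}
\maketitle

\section{Introduction}

The basic model of a degenerate variational problem with power-law growth is the energy $\int_\Omega|\nabla u|^p$, where $1<p<\infty$, $u:\Omega\to\R^N$ and $|\nabla u|$ is the Euclidean norm of the matrix $\nabla u$. Its local minimizers, the \emph{$p$-harmonic maps}, are the weak solutions in $W^{1,p}_{loc}$ of
\begin{equation}\label{sys}
\dv(|\nabla u|^{p-2}\nabla u)=0.
\end{equation}
They are smooth away from the \emph{critical points}, where $\nabla u=0$. By a theorem of Uhlenbeck \cite{U}, extended to $p<2$ in \cite{AF,H}, their gradient is H\"older continuous with some exponent. In this paper $\Omega$ is a connected open subset of $\R^2$, and we determine the best exponent.

For $N=1$ the answer is classical. The gradient is quasiregular and the critical points of a nonconstant solution are isolated \cite{BI,M}. The hodograph transformation then makes the equation linear. In this way Iwaniec and Manfredi \cite{IM} (see also Aronsson \cite{Ar}) found that the optimal order of regularity is
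\[
\beta_{\rm sc}=1+\frac{p+\sqrt{p^2+12p-12}}{6(p-1)}.
\]
Recent additions to the scalar theory include uniform higher order estimates \cite{MSTU}, a frequency formula \cite{Z}, and the extension of this exponent to higher dimensions for $p>2$ close to $2$ \cite{near}.

For $N\ge2$ the hodograph method is not available. Estimates for the Jacobian are known when $N=2$ \cite{IKO}. But to our knowledge the optimal regularity has not been found for any $p\ne2$, and it was not known whether critical points are isolated. We refer to \cite{BDW} for the role of sharp exponents in the regularity theory of the inhomogeneous problem.

Let us set
\begin{equation}\label{beta}
\beta=\frac{p-2+\sqrt{p^2+12p-12}}{2(p-1)},\qquad \mu=\frac{p(\beta-1)}2,\qquad U=r^\beta(\cos2\theta,\sin2\theta),
\end{equation}
and write $\beta=j+\alpha$ with $j$ an integer and $0<\alpha\le1$. We denote by $B_r$ the disc of radius $r$ centered at the origin. We prove the following.

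\begin{theorem}\label{main}
Let $1<p<\infty$, $p\neq2$, $N\ge2$, and let $u:\Omega\to\R^N$ be a nonconstant $p$-harmonic map.
\begin{enumerate}
\item[(i)] We have $u\in C^{j,\alpha}_{loc}(\Omega)$, and if $\overline B_1\subset\Omega$,
\[
\|\nabla u\|_{C^{j-1,\alpha}(B_{1/2})}\le C(p,N)\,\|\nabla u\|_{L^\infty(B_1)}.
\]
Moreover $|\nabla u|^{(p-2)/2}\nabla u\in C^{1,\mu-1}_{loc}(\Omega)$. Both exponents are optimal.
\item[(ii)] The critical points of $u$ are isolated.
\item[(iii)] If $0$ is a critical point, then
\[
C_0=\lim_{r\to0}\frac1{r^{2+2\mu}}\int_{B_r}|\nabla u|^p
\]
exists in $[0,\infty)$. There are linear isometries $R_r:\R^2\to\R^N$ such that, as $r\to0$,
\[
\frac{u(rx)-u(0)}{r^\beta}-\frac{1}{\sqrt{\beta^2+4}}\Big(\frac{(1+\mu)C_0}{\pi}\Big)^{1/p}R_rU(x)\longrightarrow0
\quad\text{in }C^1(\overline B_1).
\]
\end{enumerate}
\end{theorem}

The scalar and vectorial exponents are related by $(\beta-1)(\beta_{\rm sc}-1)=1/(p-1)$, and $\beta<\beta_{\rm sc}$ for every $p\ne2$. As $p\to\infty$ we have $\beta-1\sim3/p$, whereas $\beta_{\rm sc}-1\to1/3$. Optimality is the easy part, because $U$ is an explicit solution (Remark \ref{model}). Statement (ii) implies that a $p$-harmonic map which is constant on an open set is constant.

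Statement (iii) is modeled on the work of Chambolle and Lemenant \cite{CL} on the stress intensity factor of a non-smooth crack, which builds on Bonnet's monotonicity formula \cite{B}. There a topological fact, the connectedness of the crack, determines the flux through arcs of circles. Integration by parts and Wirtinger's inequality then make a normalized energy monotone, up to a correction of bounded variation. Its limit is the intensity factor, and the case of equality identifies the blow-up up to rotations.

Our proof also has two steps, after some preliminaries in Section \ref{prelim}. The first step, in Section \ref{mono}, is the monotonicity formula. The topological fact is now that the complex gradient of each scalar component $u\cdot e$ has only zeros of positive index. Averaging over $e$, we get a vector field $X$ whose flux through a circle counts these zeros. The second step, in Section \ref{blow}, is the blow-up analysis. It shows that the flux is almost an integer at all but a bounded number of scales, and this gives the endpoint estimate.

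One difference with \cite{B,CL} is the quantity which is monotone. The flux of $X$ does not change when $u$ is multiplied by a constant, so we work with the mean of $\log|\nabla u|$ on circles instead of the energy. We correct it by divergence terms fitted to $U$, in the spirit of the free Lagrangians of \cite{IO}. Two other ingredients are borrowed. The average over $e$ is the Crofton device from the theory of holomorphic curves, and the logarithmic estimate in Proposition \ref{zeros} is modeled on the proof of Reshetnyak's theorem \cite{R}.

\section{Preliminaries}\label{prelim}

We fix $p\ne2$ and $N\ge2$. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $p$ and $N$. The dot product on $\C^N$ is bilinear. We set
\[
\kappa=\frac{p-2}p\in(-1,1),\qquad a=\frac3{2\mu},\qquad \zeta_0=1-\frac1\mu .
\]
The number $\beta$ is the root larger than $1$ of
\begin{equation}\label{root}
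\beta\,\big(1+(p-1)(\beta-1)\big)=4.
\end{equation}
The two factors are $1+\mu-\kappa\mu$ and $1+\mu+\kappa\mu$. Therefore $\kappa^2\mu^2=(\mu-1)(\mu+3)$, and it follows that
\begin{equation}\label{const}
1<\mu<\frac32,\qquad 0<a-1=\frac\mu2(1-\kappa^2)<\frac12,\qquad 0<\zeta_0<\frac{|\kappa|}3,\qquad\frac{\zeta_0}\kappa=\frac{2-\beta}{2+\beta}.
\end{equation}

\begin{remark}[The model solution]\label{model}
Since $|\nabla U|^2=(\beta^2+4)r^{2\beta-2}$, equation \eqref{sys} for $U$ reduces to \eqref{root} away from the origin. As $U$ is $C^1$, it is $p$-harmonic in $\R^2$. It is homogeneous of degree $\beta\in(1,4)\setminus\{2\}$ and is not a polynomial. The field $|\nabla U|^{(p-2)/2}\nabla U$ is homogeneous of degree $\mu$. This proves the optimality in Theorem \ref{main}.
\end{remark}

We will use the following classical facts about local minimizers of $\int(\e+|\nabla u|^2)^{p/2}$, $0\le\e\le1$ (see \cite{U,AF,H}, and \cite{Mo} for analyticity).
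\begin{enumerate}
\item[(P1)] The gradient is locally H\"older continuous, with an exponent depending only on $p,N$ and a norm bounded in terms of the energy, uniformly in $\e$. Hence $p$-harmonic maps with uniformly bounded gradients are precompact in $C^1_{loc}$, modulo constants. If $u$ is $p$-harmonic near a closed disc, the minimizers $u_\e$ with the same boundary values converge to $u$ in $C^1_{loc}$ of the disc as $\e\to0$.
\item[(P2)] Minimizers are real analytic where $\e+|\nabla u|^2>0$. Where this quantity is bounded from above and below, all derivatives satisfy interior estimates.
\item[(P3)] The maximum of $|\nabla u|$ on a closed disc is attained on its boundary. (For $\e>0$ the energy density is a subsolution of a uniformly elliptic equation, and the case $\e=0$ follows by approximation.)
\end{enumerate}
The case $\e>0$ is needed only for an approximation in Proposition \ref{zeros}. To a minimizer we associate
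\[
F=(\e+|\nabla u|^2)^{\frac{p-2}4}(\partial_1u-i\partial_2u)\in\C^N,\qquad S(r)=\sup_{B_r}|F|.
\]
Thus $|F|^2=|\nabla u|^p$ when $\e=0$. On the set $\{F\ne0\}$ we define
\[
\ell=\log|F|,\qquad h=\frac{F\cdot F}{|F|^2},\qquad\nu=\frac h{1+\sqrt{1-|h|^2}},\qquad\tau=|\nu|\in[0,1],
\]
\[
b=\tfrac12\log(1+\tau^2),\qquad g=\nabla b .
\]
We have $\tau=0$ where $u$ is conformal and $\tau=1$ where $\nabla u$ has rank one. Since $\sqrt{1-|h|^2}=2|\re F\wedge\im F|/|F|^2$, the function $\nu$ is locally Lipschitz, with
\begin{equation}\label{lip}
|\nabla\nu|\le C|\nabla F|/|F|,
\end{equation}
and it is smooth where $\tau<1$.

We write $z=x_1+ix_2$ and represent a vector $(v_1,v_2)$ by the complex number $v=v_1-iv_2$, so that $\nabla\ell$ is represented by $2\ell_z$. Let $G$ be the matrix of the map $v\mapsto\nu\bar v$. It is symmetric with eigenvalues $\pm\tau$, and $\dv G$ is represented by $2\nu_{\bar z}$.

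\begin{lemma}\label{first}
There is a function $\kappa_\e$, with $|\kappa_\e|\le|\kappa|$ and $\kappa_0\equiv\kappa$, such that on $\{F\neq0\}$
\begin{align}
F_{\bar z}&=-\kappa_\e\,\ell_z\,\overline F,\label{vekua}\\
\dv G&=-\kappa_\e(1+\tau^2)\nabla\ell-2G(\nabla\ell-g).\label{divG}
\end{align}
If $\e>0$ and $F\not\equiv0$, the zeros of $F$ are isolated, and $|\nabla F|/|F|=O(|x-x_0|^{-1})$ near a zero $x_0$.
\end{lemma}

\begin{proof}
Let $\phi=\frac{p-2}4\log(\e+|\nabla u|^2)$. The vector $(e^{-\phi}F)_{\bar z}=\frac12\Delta u$ is real, and the Euler--Lagrange equation says that $(e^{\phi}F)_{\bar z}$ is purely imaginary. Together these give $F_{\bar z}=-\phi_z\overline F$. Moreover $d\phi=\kappa_\e\,d\ell$, where
\[
\kappa_\e=\frac{(p-2)s}{2+(p-2)s},\qquad s=\frac{|\nabla u|^2}{\e+|\nabla u|^2}.
\]
This proves \eqref{vekua}. It follows that $h_{\bar z}=-2\kappa_\e\ell_z-2h\ell_{\bar z}$, and we get \eqref{divG} by differentiating $\nu=\frac12e^{2b}h$.

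If $\e>0$, then $F$ and $\phi$ are analytic everywhere. The equation $F_{\bar z}=-\phi_z\overline F$ forces the lowest order term of $F$ at a zero to be holomorphic, that is, a constant vector times a power of $z-z_0$. The last assertion follows.
\end{proof}

Finally we set
\begin{equation}\label{defX}
Z=-\kappa_\e G,\qquad X=(I-Z)\nabla\ell-g .
\end{equation}

\section{A monotonicity lemma}\label{mono}

In this section we show that the mean of $\ell-\mu\log|x|$ on circles is monotone, up to a bounded correction. We first collect the tools, then we use them to control the zeros of $F$, and the formula itself comes last.

\subsection{Technical tools}

We need two rules of integration by parts. The first one carries the topological information. For $e\in\mathbb S^{N-1}$ we write $F_e=F\cdot e$, and $\mathbb E$ denotes the average over $e$.

\begin{lemma}[Integration by parts, first rule]\label{crofton}
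Let $O$ be a connected open set where $F\ne0$. Then $\dv X$ is a nonnegative measure in $O$. If $O$ is an annulus in which $\dv X=0$, the flux of $X$ through almost every concentric circle is the same integer multiple of $2\pi$.
\end{lemma}

\begin{proof}
Each $F_e$ is analytic and solves \eqref{vekua}. As in Lemma \ref{first}, either $F_e\equiv0$ in $O$, or its zeros are isolated and have positive index. The first case occurs only for $e$ in a proper linear subspace $\mathcal K$. We claim that
\begin{equation}\label{cro}
\psi:=X_1\,dx_2-X_2\,dx_1=\mathbb E\,\im\frac{dF_e}{F_e},
\end{equation}
the average being absolutely convergent in $L^1_{loc}(O)$.

Assume first that $\tau\not\equiv1$. The analytic function $1-|h|^2$ is then positive almost everywhere and its logarithm is locally integrable. Since $\mathbb E\,(e_1^2+s^2e_2^2)^{-1/2}\le C\log(2/s)$ for $0<s\le1$, the singular value decomposition of $\nabla u$ gives
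\[
\mathbb E\,\frac{|F|}{|F_e|}\le C\log\frac2{1-|h|^2}.
\]
This proves the absolute convergence.

Now fix $x_0$ with $\tau(x_0)<1$. Let $n_1,n_2$ be an orthonormal basis of the range of $\nabla u(x_0)$, and $n=(n_1+in_2)/\sqrt2$. Near $x_0$ we write $F=c_+n+c_-\bar n+F^\perp$, where $F^\perp$ is orthogonal to $n_1,n_2$ and vanishes at $x_0$. We orient the basis so that $|c_+|>|c_-|$. Up to terms of second order at $x_0$, we have $|F|^2=|c_+|^2+|c_-|^2$ and $F\cdot F=2c_+c_-$. Hence, at $x_0$,
\[
\nu=c_-/\overline{c_+},\qquad d\log|c_+|=d(\ell-b).
\]
The contribution of $dF^\perp$ to $\mathbb E\,dF_e/F_e$ vanishes by symmetry. What remains is the mean of $(dc_++\omega\,dc_-)/(c_++\omega c_-)$ over $|\omega|=1$, which equals $dc_+/c_+$. By \eqref{vekua}, $\partial_{\bar z}c_+/c_+=-\kappa_\e\ell_z\bar\nu$. Therefore
\[
\partial_{\bar z}\arg c_+=i\big((\ell-b)_{\bar z}+\kappa_\e\bar\nu\ell_z\big)=\tfrac i2(X_1+iX_2),
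\]
which is \eqref{cro}.

If $\tau\equiv1$, then locally $F=c_+n_1$ with $n_1$ a real unit vector, and \eqref{vekua} shows that $n_1$ is constant. In this case $dF_e/F_e=dc_+/c_+$, $\nu=c_+/\overline{c_+}$ and $b$ is constant, so the same computation applies.

By \eqref{cro} and Fubini's theorem, $\dv X$ is $2\pi$ times the average of the counting measures of the zeros of $F_e$, with multiplicities. In particular it is nonnegative.

Suppose that it vanishes in an annulus $O$. Then almost every $F_e$ has no zero in $O$. A zero of positive index persists when $e$ is perturbed, so no $F_e$ with $e\notin\mathcal K$ has a zero. The winding number of $F_e$ around the annulus is thus locally constant on $\mathbb S^{N-1}\setminus\mathcal K$. It is even in $e$, hence constant, and we conclude by \eqref{cro}.
\end{proof}

The next lemma is purely algebraic, and it is where the value of $\beta$ matters. Given $K\ge2$ we set
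\[
k(\tau)=\min\Big(\frac1{1-\tau^2},K\Big),\qquad B(\tau)=\int_0^\tau\frac{2s^3k(s)}{1+s^2}\,ds .
\]
For real numbers $q,g,\xi$, and parameters $\tau\in[0,1]$ and $|\zeta|\le|\kappa|\tau$, let
\begin{align*}
\mathcal Q(q,g)&=aq\big((1-\zeta)q-g\big)+k\big((1+\tau^2)g^2-(1-\tau^2)\zeta qg\big),\\
\mathcal P(q,g,\xi)&=\mathcal Q(q,g)-\frac\mu2(1-\zeta)(\zeta-\zeta_0)q\xi+\frac{\mu^2}2(\zeta-\zeta_0)^2\xi^2\\
&\qquad+\mu\zeta\big(1-(1-\tau^2)k\big)g\xi .
\end{align*}

\begin{lemma}\label{algebra}
One can choose $K=K(p)$ so that $\mathcal Q\ge c(q^2+g^2)$ and, when $|\zeta|=|\kappa|\tau$,
\[
\mathcal P\ge c\big(q^2+g^2+(\zeta-\zeta_0)^2\xi^2\big).
\]
\end{lemma}

\begin{proof}
Let $y=1-\zeta\in[1-|\kappa|,2)$ and $\chi=(1-\tau^2)k\in[0,1]$, and set
\[
\mathcal Q'=\mathcal Q-\frac{y^2}8q^2=y\Big(a-\frac y8\Big)q^2-(a+\chi\zeta)qg+k(1+\tau^2)g^2.
\]
Then
\begin{equation}\label{square}
\mathcal P=\mathcal Q'+\frac12\Big(\mu(\zeta-\zeta_0)\xi-\frac y2q\Big)^2+\mu\zeta(1-\chi)g\xi .
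\end{equation}

Suppose first that $1-\tau^2<1/K$, so that $k=K$ and $\tau>1/2$. The coefficient of $q^2$ in $\mathcal Q'$ is at least $\frac34(1-|\kappa|)$. If $|\zeta|=|\kappa|\tau$, then $|\zeta-\zeta_0|\ge|\kappa|/6$ by \eqref{const}. So this term and the square in \eqref{square} together dominate $q^2+\xi^2$, with a constant independent of $K$. The coefficients of $qg$ and $g\xi$ are bounded by $5/2$, while that of $g^2$ is at least $K$. Both inequalities follow for $K$ large, and we fix such a $K$.

Suppose now that $1-\tau^2\ge1/K$, so that $\chi=1$. By \eqref{square} and the compactness of the set of parameters, it suffices to show that $\mathcal Q'$ is positive definite. The coefficient of $g^2$ is $\frac{1+\tau^2}{1-\tau^2}\ge\frac{1+\zeta^2}{1-\zeta^2}$. Expanding in powers of $a-1$ we find
\begin{multline*}
(1+\zeta)\Big[4\,\frac{1+\zeta^2}{1-\zeta^2}\,y\Big(a-\frac y8\Big)-(a+\zeta)^2\Big]\\
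=\frac y2(5+\zeta^2)+2(a-1)y^2-(a-1)^2(1+\zeta).
\end{multline*}
By \eqref{const}, $a-1\le\frac12$ and $a-1\le\frac34(1-\zeta^2)$. Hence $(a-1)^2(1+\zeta)\le\frac38y(1+\zeta)^2\le\frac32y$. The right-hand side is therefore at least $y>0$, as required.
\end{proof}

From now on $B$ stands for the bounded function $B(\tau(x))$. It satisfies $\nabla B=2\tau^2k\,g$. Where $\tau>0$, the reflection $E=G/\tau$ is smooth, and we set $\Theta=\frac12E\dv E$.

\begin{lemma}[Integration by parts, second rule]\label{second}
Extend $B\Theta$ and $\nabla B\cdot\Theta$ by zero to $\{\tau=0\}$. Then on $\{F\ne0\}$ we have $\dv(B\Theta)=\nabla B\cdot\Theta$, $|B\Theta|\le C(|\nabla\ell|+|g|)$, and
\begin{equation}\label{BP}
-\nabla B\cdot(X+\Theta)=k\big((1+\tau^2)|g|^2-(1-\tau^2)Z\nabla\ell\cdot g\big).
\end{equation}
\end{lemma}

\begin{proof}
If $\vartheta$ is the angle of the axis of $E$, then $\Theta=(\partial_2\vartheta,-\partial_1\vartheta)$. So $\dv\Theta=0$ where $\tau>0$. By \eqref{divG} and $\tau\nabla\tau=(1+\tau^2)g$,
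\[
2\tau^2\Theta=G\dv G-\tau\nabla\tau=(1+\tau^2)Z\nabla\ell-2\tau^2\nabla\ell-(1-\tau^2)g .
\]
Near $\{\tau=0\}$ this field is smooth, and so is $B/\tau^2=-\log(1-\tau^4)/(2\tau^2)$. The identity $\dv(B\Theta)=\nabla B\cdot\Theta$ therefore extends there by continuity. The bound on $B\Theta$ follows from $B\le C\tau^4$. Adding $2\tau^2X$ gives
\[
2\tau^2(X+\Theta)=(1-\tau^2)Z\nabla\ell-(1+\tau^2)g,
\]
which yields \eqref{BP}.
\end{proof}

We denote by $\av{\,\cdot\,}$ the mean over the circle of radius $e^t$ centered at $0$. The last tool shows that a flux between $0$ and $2\pi$ has to grow with the radius.

\begin{lemma}[Wirtinger type inequality]\label{wirt}
Assume that $F\ne0$ and $\tau\le2/3$ on the circle of radius $e^t$. Then $m(t)=\av{X\cdot x}$ is smooth near $t$, and
\[
m(t)(1-m(t))\le\tfrac52\,m'(t).
\]
\end{lemma}

\begin{proof}
Where $\tau<1$, the field $n=(F-\nu\overline F)/|F-\nu\overline F|$ is smooth. At each point it is the vector $n$ of Lemma \ref{crofton}, for the basis which makes $c_+$ positive. Thus $n\cdot n=0$, $F=c_+(n+\nu\bar n)$, and $\psi=\im(dF\cdot\bar n)/c_+=\im(dn\cdot\bar n)$. Denoting by $\perp$ the component orthogonal to $n$ and $\bar n$, we get
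\begin{equation}\label{dn}
dn=i\psi\,n+(dn)^\perp .
\end{equation}
By \eqref{vekua} we have $F_{\bar z}^\perp=0$, that is, $n_{\bar z}^\perp=-\nu\,\overline{n_z^\perp}$. Computing $d\psi$ we obtain
\begin{equation}\label{curv}
\dv X=2\big(|n_z^\perp|^2-|n_{\bar z}^\perp|^2\big)=2(1-\tau^2)|n_z^\perp|^2\ge2\,\frac{1-\tau}{1+\tau}\,\frac{|n_\theta^\perp|^2}{|x|^2}.
\end{equation}
Hence $m'(t)\ge\frac25\av{|n_\theta^\perp|^2}$.

On the circle, the function $\tilde n(\theta)=\exp\big(im\theta-i\int_0^\theta\psi\big)\,n$ is $2\pi$-periodic. By \eqref{dn}, $\tilde n'-im\tilde n$ is orthogonal to $\tilde n$ and has norm $|n_\theta^\perp|$. The Fourier coefficients $\hat n_l$ of $\tilde n$ therefore satisfy $\sum|\hat n_l|^2=1$ and $\sum l|\hat n_l|^2=m$. Since $l^2\ge l$ for every integer $l$,
\[
\av{|n_\theta^\perp|^2}=\sum l^2|\hat n_l|^2-m^2\ge m-m^2.\qedhere
\]
\end{proof}

\subsection{The zeros of the gradient}

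\begin{proposition}\label{zeros}
Let $u$ be $p$-harmonic near $\overline B_1$, with $0<S(1)\le M\,S(1/2)$. Then, with constants $C_M$ depending only on $p,N,M$:
\begin{enumerate}
\item[(a)] $\ell,b\in W^{1,3/2}(B_{7/8})$, and the $L^{3/2}$ norms of $\nabla\ell$ and $g$ are at most $C_M$;
\item[(b)] $\mm:=\dv X$ is a nonnegative measure in $B_{7/8}$, and $\mm(B_{3/4})\le C_M$;
\item[(c)] $\mm(\{x_0\})\ge c$ at every zero $x_0\in B_{7/8}$ of $F$;
\item[(d)] $S(2r)\le C_M\,S(r)$ for all $r\le1/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
We normalize $S(1)=1$ and work first with the approximations $u_\e$ of (P1). For $\e$ small we have $F\not\equiv0$ and $|F|\le2$ in $B_{15/16}$. Let $L=\ell-B/a\le1$. We write \eqref{defX} and \eqref{BP} in an orthonormal eigenbasis of $Z$, and apply the bound on $\mathcal Q$ to each of the two components. This gives
\[
a\nabla L\cdot X-\nabla B\cdot\Theta\ge c(|\nabla\ell|^2+|g|^2).
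\]
Let $\varphi>0$ be smooth and increasing on $(-\infty,1]$, with $\varphi,\varphi'\to0$ at $-\infty$ and $|\varphi''|\le\gamma\varphi'$. By Lemmas \ref{crofton} and \ref{second}, on $\{F\ne0\}$,
\begin{align*}
\dv\big(a\varphi(L)X-\varphi'(L)B\Theta\big)&\ge\varphi'(L)(a\nabla L\cdot X-\nabla B\cdot\Theta)-\varphi''(L)\nabla L\cdot B\Theta\\
&\ge c\,\varphi'(L)(|\nabla\ell|^2+|g|^2),
\end{align*}
provided that $\gamma=\gamma(p)\in(0,1)$ is fixed small enough. Near a zero $x_0$ the field under the divergence is $o(|x-x_0|^{-1})$, by Lemma \ref{first} and \eqref{lip}. The zeros can thus be cut off at no cost. For every smooth $\eta\ge0$ with compact support in $B_{15/16}$ we get
\begin{equation}\label{cacc}
c\int\eta\,\varphi'(L)(|\nabla\ell|^2+|g|^2)\le-\int\nabla\eta\cdot\big(a\varphi(L)X-\varphi'(L)B\Theta\big).
\end{equation}

We first take $\varphi(L)=(K_0-L)^{-1}$ with $K_0=1+2/\gamma$, and for $\eta$ the square of a cutoff function. The Cauchy--Schwarz inequality yields
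\[
\int_{B_{7/8}}\frac{|\nabla\ell|^2+|g|^2}{(K_0-\ell)^2}\le C.
\]
By (P1), $|F|\ge1/(2M)$ on a disc in $B_{7/8}$ whose radius depends only on $p,N,M$. Poincar\'e's inequality then bounds $\log(K_0-\ell)$ in $W^{1,2}(B_{7/8})$, and Trudinger's inequality bounds $K_0-\ell$ in $L^6$. By H\"older's inequality, $\nabla\ell$ and $g$ are bounded in $L^{3/2}$.

Let $\e\to0$. By Fatou's lemma the limit $F$ is nonzero almost everywhere. So $\ell,b,G,\kappa_\e$ converge almost everywhere, and $\nabla\ell,g$ converge weakly in $L^{3/2}$. This proves (a).

Next we take $\varphi_s(L)=(1+e^{-\gamma(L-s)})^{-1}$, $s\in\R$. We have $\varphi_s'(L)\ge c$ where $s\le\ell\le s+1$. The fields $X$ and $B\Theta$ are linear in $(\nabla\ell,g)$, with bounded coefficients which converge almost everywhere. So we can pass to the limit in \eqref{cacc}. For $u$ itself, and $\eta$ compactly supported in $B_{7/8}$, we obtain
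\begin{equation}\label{level}
c\int_{\{s<\ell<s+1\}}\eta|\nabla\ell|^2\le-\int\nabla\eta\cdot\big(a\varphi_s(L)X-\varphi_s'(L)B\Theta\big).
\end{equation}
As $s\to-\infty$, the right-hand side tends to $a\langle\dv X,\eta\rangle$. Together with (a), this proves (b).

Let $F(x_0)=0$, and let $\rho$ be a small radius such that $\ell$ is integrable on $\partial B_\rho(x_0)$. Set $v=\max(\ell,-T)$. Summing \eqref{level} over the levels we get, as $T\to\infty$,
\[
\int_{B_\rho(x_0)}|\nabla v|^2\le\big(C\,\mm(B_{2\rho}(x_0))+o(1)\big)T.
\]
By (P1), $F$ is H\"older continuous with an exponent $\alpha_0(p,N)$. So $v=-T$ on a disc of radius $\rho_T=c\,e^{-T/\alpha_0}$ around $x_0$. Integrating along radii, we see that the same integral is at least
\[
\frac{2\pi(T-O(1))^2}{\log(\rho/\rho_T)}=(2\pi\alpha_0+o(1))T.
\]
Letting $T\to\infty$ and then $\rho\to0$ gives (c).

It suffices to prove (d) for $r\le1/4$, since then $S(1)\le MC_MS(1/4)$. Let $T=\log(S(2r)/S(r))$ and $v=\min((\ell-\log S(r))^+,T)$. By \eqref{level} and (a),
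\[
\int_{B_{3/4}}|\nabla v|^2\le C_M(T+1).
\]
We have $v=0$ in $B_r$. By (P3), $v$ takes the value $T$ on every circle with radius in $(2r,3r)$. Either $v\ge T/2$ on one of these circles, or $v$ oscillates by at least $T/2$ on each of them. Integrating along radii in the first case and along circles in the second, we find $\int_{B_{3r}}|\nabla v|^2\ge cT^2$. Hence $T\le C_M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
If $F$ does not vanish identically near a point, then by (b) and (c) it has finitely many zeros near that point. So the interior of $\{F=0\}$ has no boundary point in $\Omega$. It is therefore empty, and all zeros are isolated.
\end{proof}

\subsection{The monotonicity formula}

From now on $\e=0$ and $u$ is nonconstant. The measure $\mm=\dv X$ is defined in all of $\Omega$. When $\overline B_{e^t}\subset\Omega$ we set
\[
m(t)=\frac1{2\pi}\mm(\overline B_{e^t}),\qquad\lambda=\ell-\mu\log|x|,\qquad\xi=\frac x{|x|^2}.
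\]
The function $m$ is nonnegative, nondecreasing and right continuous, and $m(t)=\av{X\cdot x}$ for almost every $t$. The distance to the model solution will be measured by
\[
D(t)=e^{2t}\av{|\nabla\lambda|^2+|(Z-\zeta_0I)\xi|^2}.
\]

\begin{proposition}[Monotonicity]\label{monot}
For every $\Lambda\ge1$ there are positive constants $\delta_\Lambda$ and $C_\Lambda$ with the following property. Let $u$ be $p$-harmonic in $B_{e^{t_2}}$. Assume that
\[
F\neq0\ \text{ and }\ |x||\nabla F|\le\Lambda|F|\quad\text{for }t_1<\log|x|<t_2,
\]
and that $m\ge1-\delta_\Lambda$ on $(t_1,t_2)$. Then there is a function $W$ on $(t_1,t_2)$, given by \eqref{defW} below, such that $|W(t)-\av\lambda|\le C_\Lambda$ and
\[
t\longmapsto W(t)+C_\Lambda\,m(t)
\]
is nondecreasing. Its derivative is at least $c\,D(t)/(1+m(t))$.
\end{proposition}

\begin{proof}
Let $q=\nabla\lambda=\nabla\ell-\mu\xi$, and consider in the annulus the vector field
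\[
V=a\lambda(X-\xi)-B(X+\Theta)+\big((2a-1)\lambda-2b\big)\xi+\frac\mu2Z\xi .
\]
Since $\dv\xi=0$, Lemma \ref{second} gives
\begin{equation}\label{divV}
\dv V=\mathcal N+2(X-\xi)\cdot\xi+(a\lambda-B)\,\mm,
\end{equation}
where
\[
\mathcal N=(aq-2\xi)\cdot(X-\xi)-\nabla B\cdot(X+\Theta)+\big((2a-1)q-2g\big)\cdot\xi+\frac\mu2\dv(Z\xi).
\]
The matrix $Z$ has trace zero and $\nabla\xi=|x|^{-2}I-2\xi\otimes\xi$. So by \eqref{divG},
\[
\dv(Z\xi)=\kappa^2(1+\tau^2)\nabla\ell\cdot\xi-2Z(\nabla\ell-g+\xi)\cdot\xi .
\]

In an orthonormal eigenbasis of $Z$, the function $\mathcal N$ splits into two terms, one for each eigenvalue $\zeta=\pm\kappa\tau$. We keep the letters $q,g,\xi$ for the corresponding components, and set $y=1-\zeta$. By \eqref{BP}, each term equals
\begin{multline*}
(aq-2\xi)\big(yq+(\mu y-1)\xi-g\big)+k\big((1+\tau^2)g^2-(1-\tau^2)\zeta(q+\mu\xi)g\big)\\
+\big((2a-1)q-2g\big)\xi+\frac\mu2\big((\kappa^2+\zeta^2-2\zeta)(q+\mu\xi)+2\zeta(g-\xi)\big)\xi .
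\end{multline*}
The terms without $\xi$ form $\mathcal Q(q,g)$, and the coefficient of $g\xi$ is $\mu\zeta(1-(1-\tau^2)k)$. Using $a\mu=\frac32$ and $\frac\mu2(1-\kappa^2)=a-1$, the coefficients of $q\xi$ and $\xi^2$ are respectively
\begin{align*}
a(\mu y-1)-2y+2a-1+\frac\mu2(y^2-1+\kappa^2)&=\frac y2(\mu y-1),\\
-2(\mu y-1)+\frac{\mu^2}2(y^2-1+\kappa^2)-\mu(1-y)&=\frac12(\mu y-1)^2.
\end{align*}
Since $\mu y-1=-\mu(\zeta-\zeta_0)$, each term is exactly $\mathcal P(q,g,\xi)$. Lemma \ref{algebra} yields
\begin{equation}\label{pos}
e^{2t}\av{\mathcal N}\ge c_1D(t)\quad\text{for a.e. }t,
\end{equation}
with $c_1=c_1(p)>0$.

We now integrate over circles. We have $\av{V\cdot x}=\sigma(t)\av\lambda+R(t)$, where
\begin{align*}
\sigma(t)&=a\,m(t)+a-1\ \ge\ a-1>0,\\
R(t)&=\Big\langle a(\lambda-\av\lambda)X\cdot x-B(X+\Theta)\cdot x-2b+\frac\mu2Z\xi\cdot x\Big\rangle_t .
\end{align*}
By assumption $|\lambda-\av\lambda|\le\pi\Lambda$ on each circle, and by \eqref{lip} we get $|R|\le C_\Lambda$. Testing \eqref{divV} with radial functions shows that $R$ is locally of bounded variation, and we take its right continuous representative. In the same identity, the term $a\av\lambda\,dm$ produced by $d\sigma$ cancels the corresponding part of $a\lambda\,\mm$. By \eqref{pos} we are left with the inequality of measures
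\[
\sigma\,d\av\lambda+dR\ge\big(c_1D+2(m-1)\big)\,dt-C_\Lambda\,dm .
\]
We define
\begin{equation}\label{defW}
W(t)=\av\lambda+\frac{R(t)}{\sigma(t)}.
\end{equation}
Since $d(R/\sigma)=\sigma^{-1}dR+R(t^-)\,d(\sigma^{-1})$ and $|d(\sigma^{-1})|\le C\,dm$, we obtain
\begin{equation}\label{dW}
dW\ge\sigma^{-1}\big(c_1D+2(m-1)\big)\,dt-C_\Lambda\,dm .
\end{equation}

It remains to absorb $2(m-1)$ when it is negative. We claim that, if $\delta_\Lambda\le1/2$ is small enough,
\begin{equation}\label{defect}
2(1-m)\le\frac{c_1}2D+10\,m'\quad\text{for a.e. }t.
\end{equation}
If $\tau\le2/3$ on the whole circle, this follows from Lemma \ref{wirt} and $m\ge1/2$. Otherwise, by \eqref{lip}, $\tau\ge1/2$ on an arc of angle at least $c/\Lambda$. On this arc both eigenvalues of $Z$ are at distance at least $|\kappa|/6$ from $\zeta_0$. Hence $D(t)\ge c/\Lambda$, and \eqref{defect} follows from $1-m\le\delta_\Lambda$. Inserting \eqref{defect} in \eqref{dW} and increasing $C_\Lambda$ completes the proof.
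\end{proof}

\section{Blow up}\label{blow}

We first show that the assumptions of Proposition \ref{monot} hold on annuli which carry little mass, unless the gradient is already nondegenerate at that scale. We write $A_r=B_{4r}\setminus\overline B_{r/4}$.

\begin{lemma}\label{small}
For every $M\geq1$ there are $\Lambda\ge1$ and $\e_0>0$, and for every $\delta>0$ there is $\e_1>0$, such that the following holds. Let $u$ be $p$-harmonic near $\overline B_{8r}$, with $0<S(8r)\le M\,S(r)$.
\begin{enumerate}
\item[(a)] If $\mm(B_{4r})\le\e_0$, then $S(r)\le\Lambda|F(0)|$.
\item[(b)] If $\mm(A_r)\le\e_0$, then $S(r)\le\Lambda|F|$ and $|x||\nabla F|\le\Lambda|F|$ for $r/2\le|x|\le2r$.
\item[(c)] If $\mm(A_r)\le\e_1$, then $\operatorname{dist}(m(t),\mathbb Z)\le\delta$ for $r/2\le e^t\le2r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $r=1$ and $S(1)=1$. If one of the statements fails, there is a sequence of counterexamples $u_i$ for which the mass of $O=B_4$, or of $O=A_1$, tends to zero. In cases (a) and (b) we also let $\Lambda\to\infty$. By (P1) we may assume that $F_i\to F$ locally uniformly in $B_8$, where $F$ comes from a nonconstant $p$-harmonic map.

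By Proposition \ref{zeros} (a), $\nabla\ell_i$ and $g_i$ converge weakly in $L^{3/2}(B_7)$, while $Z_i\to Z$ almost everywhere. Hence $X_i\rightharpoonup X$, and $\dv X=0$ in $O$. By Proposition \ref{zeros} (c), $F$ has no zero in $O$. By (P2) the convergence is locally smooth there. This is a contradiction in cases (a) and (b).

In case (c), the oscillation of $m_i$ on $[-\log2,\log2]$ tends to zero. Its mean over this interval converges to the flux of $X$ divided by $2\pi$, which is an integer by Lemma \ref{crofton}. This is again a contradiction.
\end{proof}

\begin{theorem}[Growth of the gradient]\label{growth}
If $u$ is $p$-harmonic near $\overline B_1$, then
\[
S(r)\le C\big(r^\mu S(1)+|F(0)|\big)\qquad\text{for all }r\le1 .
\]
\end{theorem}

\begin{proof}
We may assume that $u$ is nonconstant. Let $r_i=2^{-i}$ and $s_i=r_i^{-\mu}S(r_i)$. It is enough to prove the estimate at the radii $r_i$, and it is clear as long as $s_i$ decreases. After rescaling at the first index where $s_{i+1}\ge s_i$, we may thus assume that $S(1)\le2^\mu S(1/2)$.

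Proposition \ref{zeros} now gives $\mm(B_{3/4})\le C$, and $S(8r)\le MS(r)$ for all $r\le1/8$, with $M=M(p,N)$. Let $\Lambda$ and $\e_0$ be given by Lemma \ref{small}. We choose $\delta<\min(\delta_\Lambda,\e_0/4\pi)$, and a corresponding $\e_1\le\e_0/2$.

Let $J\in\{3,4,\dots,\infty\}$ be the first index with $\mm(B_{4r_J})\le\e_0$. For $i\ge J$ we have $S(r_i)\le\Lambda|F(0)|$. It remains to show that $s_i\le Cs_0$ for $3\le i<J$.

Call such an index \emph{good} if $\mm(A_{r_i})\le\e_1$. The annuli $A_{r_i}$ have bounded overlap, so at most $C$ of these indices are not good. If $i$ is good and $r_i/2\le e^t\le2r_i$, then
\[
m(t)\ge\frac{\e_0-\e_1}{2\pi}>\delta,
\]
and Lemma \ref{small} (c) forces $m(t)\ge1-\delta$. By Lemma \ref{small} (b), the mean of $\lambda$ on $\partial B_{r_i}$ differs from $\log s_i$ by at most $\log\Lambda$.

If $i,i+1,\dots,i'$ are all good, Proposition \ref{monot} applies between the radii $r_{i'}/2$ and $2r_i$. Since $m\le C$, it gives $s_{i'}\le Cs_i$, whatever the value of $i'-i$. On the other hand $s_{i+1}\le2^\mu s_i$ for every $i$. There are at most $C$ maximal strings of good indices and at most $C$ other steps. The result follows.
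\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (i)]
We normalize $\|\nabla u\|_{L^\infty(B_1)}=1$. For $x\in B_{1/2}$ we set $d(x)=|\nabla u(x)|^{1/(\beta-1)}=|F(x)|^{1/\mu}\le1$. If $d=d(x)>0$, the map $v(y)=d^{-\beta}u(x+dy)$ is $p$-harmonic and $|\nabla v(0)|=1$. Theorem \ref{growth}, applied in $B_{1/4}(x)$, shows that $|\nabla v|\le C$ in $B_{1/4}$. By (P1), $|\nabla v|\ge1/2$ in a disc $B_{2c}$. By (P2), all the derivatives of $v$ are bounded in $B_c$. Therefore
\begin{equation}\label{der}
|\nabla^lu|\le C_l\,d(x)^{\beta-l},\qquad|\nabla^lF|\le C_l\,d(x)^{\mu-l}\qquad\text{in }B_{cd(x)}(x),\quad l\ge1.
\end{equation}
For $1\le l\le j$ the derivative $\nabla^lu$ thus tends to zero at the critical points. Since these are isolated, $u\in C^j$.

Let $x,y\in B_{1/2}$ with $d(y)\le d(x)$. If $|x-y|<c\,d(x)$, we use \eqref{der} with $l=j+1$ and get
\[
|\nabla^ju(x)-\nabla^ju(y)|\le C\,d(x)^{\alpha-1}|x-y|\le C|x-y|^\alpha .
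\]
Otherwise the left-hand side is at most $C\,d(x)^\alpha\le C|x-y|^\alpha$. The same argument shows that $F\in C^{1,\mu-1}$. Optimality was proved in Remark \ref{model}.
\end{proof}

We finish with the convergence of the blow-up sequence, which comes from the case of equality in the monotonicity formula.

\begin{proof}[Proof of Theorem \ref{main} (iii)]
Here the constants may depend on $u$. By Proposition \ref{zeros} (d), there is $M$ such that $S(8r)\le MS(r)$ for all small $r$. Since $\mm(A_r)\to0$, Lemma \ref{small} (b) holds for all small $r$. By Lemma \ref{small} (c), the limit $m(-\infty)$ is an integer, and it is positive by Proposition \ref{zeros} (c). So $m\ge1$, and Proposition \ref{monot} applies on an interval $(-\infty,t_2)$. In particular $W$ has a limit in $[-\infty,\infty)$ as $t\to-\infty$. Moreover $W(t)$ stays at bounded distance from $\log(r^{-\mu}S(r))$, where $r=e^t$.

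If the limit is $-\infty$, then $S(r)=o(r^\mu)$ and the statement holds with $C_0=0$.

Assume that the limit is finite. Then $S(r)$ is comparable to $r^\mu$, and $D$ is integrable near $-\infty$. The maps $u_r(x)=r^{-\beta}(u(rx)-u(0))$ are precompact in $C^1_{loc}(\R^2)$. Let $v$ be the limit of a sequence of them with $r\to0$. By Lemma \ref{small} (b) and (P2), $\nabla v\ne0$ and the convergence is locally smooth in $\R^2\setminus\{0\}$. In this set the quantities attached to $v$ satisfy
\begin{equation}\label{equal}
\nabla\lambda=0,\qquad Z\xi=\zeta_0\xi .
\end{equation}

By \eqref{const}, the second identity means that $\nu=\frac{\beta-2}{\beta+2}e^{-2i\theta}$. So $\tau$ is a constant less than $1$, and $X=\mu(1-\zeta_0)\xi=\xi$. Then $\psi=d\theta$, and \eqref{curv} gives $(dn)^\perp=0$. By \eqref{dn}, $n=e^{i\theta}n_0$ for a constant unit vector $n_0$ with $n_0\cdot n_0=0$. Since $\lambda$ is constant, $\partial_1v-i\partial_2v$ is a positive constant multiple of
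\[
|x|^{\beta-1}\big((\beta+2)e^{i\theta}n_0+(\beta-2)e^{-3i\theta}\,\overline{n_0}\big)=4\,\partial_z\re\big(|x|^\beta e^{2i\theta}n_0\big).
\]
As $v(0)=0$, we conclude that $v=c_*\mathcal RU$, where $c_*>0$ and $\mathcal R$ is the isometry $y\mapsto\sqrt2\re((y_1+iy_2)n_0)$.

It remains to see that $c_*$ does not depend on the sequence. The correction $R(t)/\sigma(t)$ in \eqref{defW} is invariant under scaling, and is determined by $\nabla\ell$ and $G$. By \eqref{equal} these fields are the same for all the limits $v$. Hence $R/\sigma$ converges as $t\to-\infty$, and so does $\av\lambda=W-R/\sigma$. The limit of $\av\lambda$ determines $c_*$. Consequently
\[
\frac1{r^{2+2\mu}}\int_{B_r}|\nabla u|^p=\int_{B_1}|\nabla u_r|^p\longrightarrow\frac{\pi\,c_*^p\,(\beta^2+4)^{p/2}}{1+\mu}=C_0 .
\]
We take for $R_r$ an isometry $\mathcal R$ minimizing $\|u_r-c_*\mathcal RU\|_{C^1(\overline B_1)}$, and the theorem is proved.
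\end{proof}

\end{document}
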